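\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremP}{Pushing Theorem}
\newtheorem*{theoremT}{Tower Theorem}
\newtheorem*{corollary*}{Corollary}

\DeclareMathOperator{\Out}{\mathsf{Out}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\MCG}{\mathsf{MCG}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\PFS}{\mathcal{PFS}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bdy}{\partial}

\title{A polynomial distance formula for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the word metric on $\Out(F_n)$ is determined, up to a polynomial, by projections to the free splitting complex of $F_n$ and to the pointed free splitting complexes of its proper free factors. When the projections to proper free factors are bounded, word length is linearly comparable to distance in the free splitting complex. We also compare the word metric with the Lipschitz metric on outer space, and we give a polynomial time algorithm which factors an outer automorphism into a number of generators that is polynomial in the least possible number.
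\end{abstract}

\section{Introduction}

The modern theory of the mapping class group $\MCG(S)$ rests on two theorems of Masur and Minsky. The first says that the curve complex is hyperbolic \cite{MM1}. The second, the distance formula, recovers the word metric from the projections to the curve complexes of all subsurfaces \cite{MM2}. In particular these projections miss nothing: a mapping class whose projections are all small is a short word in the generators.

For $\Out(F_n)$ the first theorem has good analogues. The free factor complex \cite{BF1} and the free splitting complex $\FS(F_n)$ \cite{HMhyp} are hyperbolic, and the actions on them have strong consequences for subgroups, such as the $H^2_b$-alternative of Handel and Mosher \cite{HMbdd}. Analogues of subsurface projection were constructed by Sabalka and Savchuk \cite{SS}, Hamenst\"adt and Hensel \cite{HH}, Bestvina and Feighn \cite{BF2}, and Taylor \cite{Tay}. They give lower bounds for word length. We know of no upper bound in terms of projections, and there are real obstacles to finding one. For $n\ge3$ the Dehn function of $\Out(F_n)$ is exponential \cite{BV,HMdist}, so the group is not hierarchically hyperbolic \cite{BHS}. Efficient paths may also be forced to backtrack in the complexes of free factors \cite{QR}.

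Handel and Mosher have suggested that the groups $\Aut(B)$, for free factors $B<F_n$, may play the part of the mapping class groups of subsurfaces, and they have proposed studying the \emph{pointed} free splitting complexes on which these groups act \cite[Introduction]{HMII}. We show that these complexes do detect the word metric, with polynomial control. To state the results we need some definitions.

Fix $n\ge2$, a basis $x_1,\dots,x_n$ of $F=F_n$, and a word length $|\cdot|$ on $\Out(F)$. Let $T$ be the Cayley tree of this basis. If $\Phi\in\Aut(F)$ represents $\phi\in\Out(F)$, let $T_\phi$ be the Cayley tree of the basis $\Phi(x_1),\dots,\Phi(x_n)$. As an $F$-tree it depends only on $\phi$. Throughout the paper $C$ denotes a positive constant depending only on $n$ and the chosen word length, whose value may change from line to line.

\smallskip\textbf{Pointed free splittings.} A \emph{free splitting} of a free group $B$ of rank $\ge2$ is a nontrivial minimal action on a simplicial tree $\Sigma$ with trivial edge stabilizers. A \emph{pointed free splitting} is a pair $(\Sigma,p)$ with $p\in\Sigma$. Both are taken up to equivariant homeomorphism. They form the vertices of graphs $\FS(B)$ and $\PFS(B)$. Two vertices are adjacent if one is obtained from the other by collapsing an invariant subforest of some invariant subdivision, respecting base points in the pointed case.

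\smallskip\textbf{Projections.} Let $U$ be a minimal simplicial tree with a free $F$-action, and let $B$ be a nontrivial proper free factor, with minimal subtree $U^B$. For $\xi\in\bdy F-\bdy B$, let $p_\xi(U)$ be the point of $U^B$ closest to $\xi$.
\begin{itemize}
\item If $\rank B\ge2$, the projection of $U$ associated to $(B,\xi)$ is the vertex $(U^B,p_\xi(U))$ of $\PFS(B)$.
\item If $B=\langle b\rangle$ and $\xi,\eta\notin\bdy B$, the projection of $U$ associated to $(b,\xi,\eta)$ is a real number: the signed distance from $p_\xi(U)$ to $p_\eta(U)$ along the axis of $b$, measured in periods of $b$.
\end{itemize}
The second kind corresponds to annular projection. Define
\begin{align*}
K(\phi)&=1+\sup\{\text{distance between the images of $T$ and $T_\phi$}\},\\
\Delta(\phi)&=d_{\FS(F)}(T,T_\phi),
\end{align*}
where the supremum is over all the projections just described. Our main result is the following.

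\begin{theoremA}
For every $\phi\in\Out(F_n)$,
$$\frac1C\bigl(K(\phi)+\Delta(\phi)\bigr)\ \le\ 1+|\phi|\ \le\ C\,K(\phi)^{n^3}\,\bigl(1+\Delta(\phi)\bigr).$$
\end{theoremA}

Thus word length is polynomially equivalent to the largest projection distance. The base points cannot be omitted. For example, let $\phi$ multiply $x_n$ by a word in $x_1,\dots,x_{n-1}$ and fix the other generators. Then for each free factor $B$ of rank $\ge2$ the trees $T^B$ and $T^B_\phi$ are at distance at most $2$ in $\FS(B)$, however long the word is.

Theorem~A is weaker than the Masur--Minsky formula in two ways. It gives polynomial rather than linear equivalence, and we do not claim that the graphs $\PFS(B)$ are hyperbolic. No estimate by a supremum can be linear, even in $\Out(F_2)=GL_2(\Z)$. We do not know whether there is a linear formula in terms of a sum.

\smallskip\textbf{Stretching and winding.} The second form of the formula can be read directly from the words defining $\phi$. Call a segment of $T$ \emph{admissible} if it lies in a fundamental domain for the axis of a conjugate of $\Phi(x_i)$, or of $\Phi(x_ix_j)$ with $i\ne j$. Let
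$$\lambda(\phi)=1+\log\,(\text{maximal length of an admissible segment}).$$
Up to an additive constant, this is the Lipschitz distance in outer space from $T_\phi$ to $T$.

If $\rank B\ge2$, a segment of $T^B$ is \emph{$B$-simple} if it lies in $T^{B'}$ for some proper free factor $B'$ of $B$. The \emph{winding} $\omega_B(z)$ of a segment $z\subset T^B$ is the least number of $B$-simple segments that cover $z$. If $\rank B=1$, let $\omega_B(z)$ be the least number of periods that cover $z$. Let $\omega(\phi)$ be the maximum of $1$ and all the numbers $\omega_B(z)$, where $B$ is a nontrivial proper free factor and $z\subset T^B$ is admissible. The rank one terms are a version of the twisting function of Alibegovi\'c \cite{Ali}.

\begin{theoremB}
For every $\phi\in\Out(F_n)$,
$$\frac1C\bigl(\lambda(\phi)+\omega(\phi)\bigr)\ \le\ 1+|\phi|\ \le\ C\bigl(\lambda(\phi)\,\omega(\phi)\bigr)^{n-1}.$$
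Moreover, if $n\ge3$ then for each $m\ge2$ there exists $\phi$ with $\lambda(\phi)\le C\log m$, $\omega(\phi)\le Cm$ and $|\phi|\ge m^{n-2}/C$.
\end{theoremB}

The exponent of $\omega$ is therefore within one of the best possible. Theorem~B is analogous to Rafi's comparison of the Teichm\"uller and marking metrics \cite{Raf}, in which the discrepancy comes from twisting about curves. Here it comes from winding in free factors of every rank. The proof is effective.

\begin{theoremC}
For fixed $n$ there is an algorithm which, given the reduced words $\Phi(x_1),\dots,\Phi(x_n)$, writes $\phi$ as a product of at most $C(1+|\phi|)^{2n-2}$ generators, in time polynomial in the total length of these words.
\end{theoremC}

By contrast, Nielsen reduction and Stallings folding can take a number of steps exponential in $|\phi|$.

\subsection*{Methods of proof}

The lower bounds are short, and follow the construction of Lipschitz retractions in \cite{HMdist}. The upper bounds come from two theorems.

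The first builds a short path in $\Out(F)$. For $z\subset T^B$, let $|z|_B$ be its length when each natural edge of $T^B$ is rescaled to have length one. In rank one, rescale the period instead. Let $Q_k=Q_k(\phi)$ be the maximum of $1$ and the numbers $|z|_B$, over admissible $z\subset T^B$ with $\rank B\le k$. Put $q_k=1+\log Q_k$.

\begin{theoremP}
$1+|\phi|\le C\,\lambda\,\omega^{n-1}\,q_{n-1}^{\,n-2}$, where $\lambda=\lambda(\phi)$ and $\omega=\omega(\phi)$.
\end{theoremP}

To prove it we arrange the Stallings folds for $\phi$ into $O(\lambda)$ slides, each of which pushes the end of an edge along a path in a proper subgraph. Such a path can be very long. We cut it into simple pieces. For each piece we change the marking of the subgraph until the piece lies in a still smaller subgraph, push along it there, and change the marking back. So the path we construct backtracks, as \cite{QR} suggests it should. Grouping folds into logarithmically many steps is also the idea of Linton's compressed folding algorithm \cite{Lin}. We count the steps with a potential adapted from Algom-Kfir and Bestvina \cite{AKB}, and we change markings by an argument close to that of Silva and Weil \cite{SW}.

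The second theorem turns long words into large projections. A \emph{$B$-tower of height $m$} is a chain $y_0\subset y_1\subset\dots\subset y_m$ of nondegenerate admissible segments of $T^B$ such that each $y_{j+1}$ contains a $B$-translate of $y_j$ meeting $y_j$ in at most a point.

\begin{theoremT}
If $B$ is a proper free factor of rank $k$, every $B$-tower has height at most $CK(\phi)^k$. Every $F$-tower has height at most $CK(\phi)^{n-1}(1+\Delta(\phi))$.
\end{theoremT}

Its proof is modeled on the Kobayashi--Luo argument that the curve complex is unbounded (see \cite{MM1}). The idea of following an increasing chain of free factors supporting a nested family of paths appears in Handel and Mosher's theory of filling paths \cite{HMIII}. We use none of their results, and no hyperbolicity.

\subsection*{Application to subgroups}

The upper bound in Theorem~A is linear in $\Delta$. This gives an analogue of the ``bounded combinatorics'' case of the Masur--Minsky formula.

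\begin{corollary*}
Let $\Gamma<\Out(F_n)$ be a subgroup on which $K$ is bounded. Then the orbit map from $\Gamma$, with the metric induced from $\Out(F_n)$, to $\FS(F_n)$ is a quasi-isometric embedding.
\end{corollary*}

\begin{proof}
By Theorem~A, $1+|\phi|$ and $1+\Delta(\phi)$ are within a constant ratio for $\phi\in\Gamma$. Both metrics are invariant under $\Gamma$.
\end{proof}

\subsection*{Outline of the logic}

\noindent$\bullet$ Section~\ref{SectionReduction}: The Pushing and Tower Theorems imply Theorems A and B.

\noindent$\bullet$ Section~\ref{SectionTower}: Proof of the Tower Theorem.

\noindent$\bullet$ Section~\ref{SectionPushing}: Proofs of the Pushing Theorem and of Theorem C.

\section{Background material}

\subsection{Splittings and projections}

The \emph{natural vertices} of a free splitting are the points of valence $\ge3$ and the points with nontrivial stabilizer. They cut the tree into \emph{natural edges}, which fall into at most $3n$ orbits. A free splitting on which the action is free is called a \emph{free tree}. Vertex stabilizers of a free splitting are trivial or proper free factors, and every pointed free splitting is a collapse of a pointed free tree. Moving the base point across one natural edge moves a vertex of $\PFS(B)$ by at most $2$. A Nielsen move changes a pointed rose by at most $2$, so $\PFS(B)$ is connected. Forgetting the base point does not increase distances.

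Let $R=T/F$. For a free factor $B$ the graph $T^B/B$ is the \emph{core graph} of $B$, and it is immersed in $R$. We use Stallings folds \cite{Sta} freely. We also use the following facts:
\begin{itemize}
\item connected subgraphs of marked graphs represent free factors;
\item intersections of free factors are free factors;
\item a free factor containing a nontrivial power of $g$ contains $g$.
\end{itemize}

We fix $\phi$ from now on and write $K,\Delta,\lambda,\omega$ for its invariants.

\begin{lemma}\label{LemmaLipschitz}
$K+\Delta\le C(1+|\phi|)$.
\end{lemma}

\begin{proof}
It suffices to bound the change in each projection between Cayley trees $U,U'$ of two bases that differ by a Nielsen move. The bound in $\FS(F)$ is clear. The identity of $F$ extends to an equivariant quasi-isometry $f\colon U\to U'$ with uniform constants. Below, ``near'' means within a uniform distance in $U$ or $U'$.

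The map $f$ coarsely preserves geodesics, centers of ideal triangles, and closest point projections. So it takes $p_\xi(U)$ near $p_\xi(U')$. It takes each branch point of $U^B$ near a branch point of $U'^B$, and the same holds for its coarse inverse. In rank one the bound follows, because a period has length at least one.

In higher rank, give $U^B$ and $U'^B$ the vertex sets consisting of the branch points and the orbit of the base point. Choose an equivariant pointed map $U^B\to U'^B$ which is injective or constant on edges and takes each vertex $u$ to a vertex near $f(u)$. Consider a vertex in the image of an edge $[u,v]$. It is near $f(w)$ for some vertex $w$. Then $w$ is near $[u,v]$, and hence near $u$ or $v$. So the image of $[u,v]$ contains boundedly many vertices. Up to isomorphism there are only finitely many maps of pointed graphs with this property. Since $\PFS(B)$ is connected, the bound follows.
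\end{proof}

\subsection{Admissible segments}

The elements $\Phi(x_i)$ and $\Phi(x_ix_j)$ are primitive, and their translation lengths in $T_\phi$ are at most $2$. Subsegments and translates of admissible segments are admissible. An immersed path in a graph mapping to $R$ is \emph{admissible} if its image is immersed and lifts to an admissible segment.

\begin{lemma}\label{LemmaShortest}
Choose the representative $\Phi$ to minimize $\sum_i|\Phi(x_i)|$. Then each word $\Phi(x_i)$ is a concatenation of at most three admissible paths, and the words $\Phi(x_i)^{\pm1}$ do not all begin with the same letter.
\end{lemma}

\begin{proof}
Put $g_i=\Phi(x_i)$, with axis $A_i$. The vertex $p=1$ minimizes $\sum_i d(p,g_ip)$. Suppose $p\notin A_i$, and let $V$ be the component of $T-p$ containing $A_i$. Moving $p$ one edge into $V$ decreases the $i$th term. It does not increase the $j$th term if $A_j$ meets $V$. Hence some $A_j$ misses $V$, which proves the second statement.

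The bridge from $A_j$ to $A_i$ contains the segment from $p$ to $A_i$, and it lies in a fundamental domain for the axis of $g_ig_j$. So that segment is admissible. The path $[p,g_ip]$ consists of this segment, a fundamental domain of $A_i$, and a translate of the reversed segment.
\end{proof}

\begin{lemma}\label{LemmaEnds}
Let $z\subset T^B$ be a nondegenerate admissible segment, where $B$ is a nontrivial free factor. If $\rank B=1$ then $|z|_B\le CK$. If $\rank B\ge2$ then one of the following holds.
\begin{enumerate}
\item\label{ItemInside} The segment $z$ lies in a fundamental domain for the axis of a primitive element $g$ of $B$, and a period of $g$ in $T_\phi^B$ crosses at most two natural edges.
\item\label{ItemOutside} $B\ne F$, and there are points $p,p'\in T^B$ with $z\subset[p,p']$ such that $(T^B,p)$ and $(T^B,p')$ are at distance at most $CK$ in $\PFS(B)$.
\end{enumerate}
\end{lemma}

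\begin{proof}
Let $g$ be the element witnessing that $z$ is admissible. If $g\in B$ then either \eqref{ItemInside} holds, or $B=\langle g\rangle$ and $|z|_B\le1$.

Suppose $g\notin B$. Then no nontrivial power of $g$ is in $B$, so the fixed points $\xi,\eta$ of $g$ are not in $\bdy B$. We have $z\subset[p_\xi(T),p_\eta(T)]$.

In $T_\phi$ the segment $[p_\xi(T_\phi),p_\eta(T_\phi)]$ is a point or lies on the axis of $g$. Among any three vertices of that axis, two are in the same $\langle g\rangle$-orbit, and those two are not in the same $B$-orbit. So the segment contains at most two vertices from each $B$-orbit. It therefore crosses boundedly many natural edges, or periods, of $T^B_\phi$. The triangle inequality and the definition of $K$ finish the proof.
\end{proof}

\section{Reducing Theorems A and B to the Pushing and Tower Theorems}
\label{SectionReduction}

\subsection{Winding is bounded by projections}

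Suppose $\rank B\ge2$. The axis of a primitive element of $B$ is the minimal subtree of a proper free factor. Every natural edge of $T^B/B$ lies on an embedded circle or a barbell, so every natural edge of $T^B$ is $B$-simple. Consequently a path in $T^B/B$ that avoids some natural edge has bounded winding: apart from boundedly many edges, it lies in the core of a proper subgraph.

\begin{proposition}\label{PropWinding}
$\omega\le CK$.
\end{proposition}

\begin{proof}
By Lemma~\ref{LemmaEnds} it suffices to show, for $\rank B\ge2$, that
$$\omega_B[p,p']\le C\bigl(1+d_{\PFS(B)}((T^B,p),(T^B,p'))\bigr).$$

Let $\mathcal A$ be the graph whose vertices are the primitive elements of $B$ (not their conjugacy classes). Two elements are adjacent if they lie in a common basis or in a common proper free factor. By Nielsen's theorem $\mathcal A$ is connected.

If $g,g'$ are adjacent, then any point of the axis of $g$ in $T^B$ is joined to any point of the axis of $g'$ by at most three $B$-simple segments. This is clear when $g,g'$ lie in a common proper free factor. When they lie in a common basis, the bridge between their axes, if they are disjoint, lies on the axis of the primitive element $gg'$.

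A primitive element is \emph{short} in a pointed free tree if it moves the base point across at most $10n$ natural edges. Up to $\Aut(B)$ there are finitely many pointed free trees, so the short elements of each form a set of uniformly bounded diameter in $\mathcal A$. Say that $g$ is \emph{visible} in $(\Sigma,s)\in\PFS(B)$ if it is short in some pointed free tree that collapses to $(\Sigma,s)$.

The visible elements also form a set of bounded diameter. To see this, collapse $(\Sigma,s)$ to a one edge splitting whose base point is a natural vertex, with stabilizer $A\ne1$. Take any pointed free tree collapsing to $(\Sigma,s)$. In its quotient graph, $A$ is represented by a subgraph containing the base point. A path in this subgraph that runs to an embedded circle, around it, and back gives a short element of $A$. Any two distinct primitive elements of $A$ are adjacent in $\mathcal A$, and the diameter bound follows.

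Adjacent vertices of $\PFS(B)$ have a common visible element. So a path of length $d$ from $(T^B,p)$ to $(T^B,p')$ gives a path of length at most $C(d+1)$ in $\mathcal A$, from an element short in $(T^B,p)$ to an element short in $(T^B,p')$. The axes of these two elements pass within boundedly many natural edges of $p$ and $p'$ respectively. Hence $p$ and $p'$ are joined by a chain of at most $C(d+1)$ simple segments, and this chain covers $[p,p']$.
\end{proof}

\subsection{Long segments contain tall towers}

\begin{lemma}\label{LemmaDoubling}
Let $B\le F$ be a free factor of rank $k\ge2$, and put $Q=Q_{k-1}$. Let $y\subset T^B$ be admissible and $B$-simple, with $|y|_B\ge CQ$. Then $y$ contains two nonoverlapping $B$-translates of a segment $y'$ with $|y'|_B\ge|y|_B/(CQ^2)$.
\end{lemma}

\begin{proof}
Let $S=T^B/B$, with natural edges of length one, and measure all lengths in $S$. Choose a proper free factor $B'<B$ with $y\subset T^{B'}$. Attach loops at a vertex of the core graph of $B'$ to obtain a homotopy equivalence $G_0\to S$ that immerses each edge. Factor this map as a sequence of folds of unit edges,
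$$G_0\to G_1\to\dots\to S.$$
The vertices of $G_t$ are its branch points and the images of the vertices of $G_0$. So $G_t$ has at most $E$ edges, where $E$ depends only on $n$. Every point of $G_t$ has two directions with distinct images in $S$, so $G_t$ has no vertex of valence one. The segment $y$ gives an immersed path in each $G_t$.

Let $m_t$ be the length of the longest edge of $G_t$, and put $\theta=|y|_B/(10EQ)$. We may assume $\theta\ge2$. In $G_0$ the path $y$ meets at most $Q+2$ edges, counted with multiplicity, so $m_0\ge\theta$. Also $m_{t+1}\ge m_t-2$, and the last value of $m_t$ is $1$. So we may fix $t$ with $\theta\le m_t\le2\theta$.

Call an edge of $G_t$ \emph{long} if its length is at least $\epsilon=\theta/(E(Q+3))$. If $y$ fully crosses some long edge twice, we are done.

Otherwise $y$ meets the long edges in at most $E+2$ subpaths, each of length at most $2\theta$. The rest of $y$ has total length at least $4E\theta$ and consists of at most $4E$ pieces. So some piece of length at least $\theta$ lies in a connected subgraph $H$ containing no long edge. The rank of $H$ is less than $k$, and its volume is less than $v=\theta/(Q+3)$.

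Fold $H$ to an immersed graph. The piece remains an immersed path in this graph, and more than $\theta-2v=(Q+1)v$ of its length lies in the core. Each natural edge or period of the core has length less than $v$. We obtain an admissible segment $z\subset T^{A}$ with $\rank A<k$ and $|z|_A>Q$, contrary to the definition of $Q$.
\end{proof}

Subsegments and $B$-translates of $B$-simple segments are $B$-simple, so the lemma can be iterated. It follows that an admissible $B$-simple segment $y$ contains a $B$-tower whose height $m$ satisfies
\begin{equation}\label{EqHeight}
\log|y|_B\le C\,q_{k-1}\,(m+1).
\end{equation}

\subsection{Proofs of the inequalities}

\begin{proof}[Proof of Theorem A]
The lower bound is Lemma~\ref{LemmaLipschitz}. For the upper bound we estimate the terms in the Pushing Theorem.

By Lemma~\ref{LemmaEnds} we have $q_1\le CK$. Let $2\le k\le n-1$. An admissible segment in a factor $B$ of rank $k$ is a union of at most $\omega\le CK$ admissible $B$-simple segments. By \eqref{EqHeight} and the Tower Theorem, $q_k\le CK^kq_{k-1}$. Hence
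$$q_{n-1}\le CK^{n(n-1)/2}.$$
Every admissible segment lies on the axis of a primitive element, and so is $F$-simple. Applying \eqref{EqHeight} and the Tower Theorem with $B=F$ gives
$$\lambda\le C\,q_{n-1}K^{n-1}(1+\Delta).$$
The Pushing Theorem and Proposition~\ref{PropWinding} now give
$$1+|\phi|\le CK^{2(n-1)}q_{n-1}^{\,n-1}(1+\Delta)\le CK^{n^3}(1+\Delta).\qedhere$$
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem B]
Each generator multiplies cyclic word lengths by a bounded factor, so $\lambda\le C(1+|\phi|)$. The bound on $\omega$ follows from Proposition~\ref{PropWinding} and Lemma~\ref{LemmaLipschitz}. The upper bound follows from the Pushing Theorem, because $q_{n-1}\le\lambda$.
\end{proof}

\subsection{The examples in Theorem B}

Fix $m\ge2$. Define sets of positive words by $\mathcal U_1=\{x_1^j: 1\le j\le m\}$ and
$$\mathcal U_k=\{u_1x_k\,u_2x_k\cdots u_mx_k : u_j\in\mathcal U_{k-1}\}.$$
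For $u\in\mathcal U_{n-1}$ let $\phi_u$ send $x_n$ to $x_nu$ and fix the other generators. These are $m^{m^{n-2}}$ distinct outer automorphisms. Balls in $\Out(F)$ grow at most exponentially, so $|\phi_u|\ge m^{n-2}/C$ for some $u$. Clearly $\lambda(\phi_u)\le C\log m$.

Let $z\subset T^B$ be admissible for $\phi_u$, and let $x_k$ be the generator of largest index in its label. If $k=n$ then $x_k$ occurs once. Otherwise the label, or its inverse, is a subword of $ux_j$ or of $x_ix_j$. Its part in $u$ lies within a single word of $\mathcal U_k$. In all cases $x_k$ occurs at most $m+1$ times.

If $\rank B=1$, it follows that $z$ covers at most $m+2$ periods. If $\rank B\ge2$, choose a natural edge of $T^B/B$ in which $z$ reads the letter $x_k^{\pm1}$. Then $z$ meets this edge at most $m+3$ times, and the subpaths in between have bounded winding. So $\omega(\phi_u)\le Cm$. This completes the reduction of Theorem~B.

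\section{Proof of the Tower Theorem}
\label{SectionTower}

\subsection{Forcing}

Let $A\le F$ be a free factor of rank $\ge2$. A natural edge $e$ of a free splitting $\Sigma$ of $A$ divides $\bdy A$ into two nonempty clopen \emph{sides}. To define them, choose a free tree that collapses to $\Sigma$ and cut it along the lift of $e$. A nondegenerate segment $z\subset T^A$ \emph{forces} $e$ if every line of $T^A$ containing $z$ has its two ends on opposite sides of $e$. If $z$ forces $e$ then so does any larger segment. The edges of $T^A$ itself that are forced by $z$ are those which overlap $z$ in a nondegenerate segment.

\begin{lemma}\label{LemmaForce}
Let $z\subset z'\subset T^A$ be nondegenerate segments, and suppose that the set $\{g\in A: gz\subset z'\}$ lies in no proper free factor of $A$. If $z$ forces an edge of $\Sigma$, and $\Sigma'$ is adjacent to $\Sigma$ in $\FS(A)$, then $z'$ forces an edge of $\Sigma'$.
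\end{lemma}

\begin{proof}
Let $z$ force $e$. There is nothing to prove unless $\Sigma'$ is a collapse of $\Sigma$ in which $e$ maps to a vertex $v$. The stabilizer of $v$ is trivial or a proper free factor, so there exists $g\in A$ with $gz\subset z'$ and $gv\ne v$. Then $z'$ forces both $e$ and $ge$. Hence it forces every edge between them, and one of those edges is not collapsed.
\end{proof}

\begin{lemma}\label{LemmaCopies}
Let $w_1,\dots,w_N$ be nonoverlapping segments occurring in this order along $[p,p']\subset T^A$, each containing a branch point. Consider a path of length $d$ in $\PFS(A)$ from $(T^A,p)$ to $(T^A,p')$. If every $w_i$ forces an edge of every splitting on this path, then $N\le2d+1$.
\end{lemma}

\begin{proof}
Orient the $w_i$ from $p$ to $p'$. The lines containing $w_i$ run from a set $Y_i^-\subset\bdy A$ to a set $Y_i^+$. An edge forced by $w_i$ has a \emph{near} side containing $Y_i^-$ and a \emph{far} side containing $Y_i^+$. We use the same names for the corresponding closed half-trees.

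If $j\ge i+2$ then $\bdy A-Y_j^-\subsetneq Y_i^+$. The inclusion is strict because of the branch point in $w_{i+1}$. So in any splitting, the far side of an edge forced by $w_j$ is properly contained in the far side of an edge forced by $w_i$.

For $(\Sigma,s)$ on the path, let $\iota(\Sigma,s)$ be the least $i$ such that $w_i$ forces an edge whose far half-tree does not contain $s$. If there is no such $i$, put $\iota(\Sigma,s)=N+1$. Then $\iota(T^A,p)=1$ and $\iota(T^A,p')\ge N$.

Suppose that $(\Sigma,s)$ collapses to $(\Sigma',s')$. Natural edges of $\Sigma'$ correspond to natural edges of $\Sigma$ with the same sides, and half-trees map into half-trees. So $\iota(\Sigma,s)\le\iota(\Sigma',s')$.

Conversely, put $i=\iota(\Sigma,s)$ and suppose $i+2\le N$. By the nesting above, $s$ lies in the near half-tree of every edge forced by $w_{i+2}$. One such edge survives in $\Sigma'$, so $\iota(\Sigma',s')\le i+2$. That inequality is automatic if $i+2>N$. Thus $\iota$ changes by at most $2$ at each step of the path.
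\end{proof}

\subsection{Supports in a tower}

Fix a $B$-tower $y_0\subset\dots\subset y_m$. For $i<j$ let $A(i,j)$ be the smallest free factor containing all $g\in B$ with $gy_i\subset y_j$. It is nontrivial and contained in $B$. If $i'\le i<j\le j'$ then $A(i,j)\le A(i',j')$.

\begin{lemma}\label{LemmaConstant}
Suppose that $i_0<i_1<\dots<i_L$ and that $A(i_a,i_{a+1})=A$ for all $a$. If $A\ne F$ then $L\le CK$. If $A=F$ then $L\le C(1+\Delta)$.
\end{lemma}

\begin{proof}
For $a\ge1$ put $z_a=y_{i_a}\cap T^A$. The segment $y_{i_1}$ contains $y_{i_0}$ and $gy_{i_0}$ for some nontrivial $g\in A$. So $z_1$ contains a fundamental domain for the axis of $g$. Each $z_{a+1}$ contains two nonoverlapping $A$-translates of $z_a$. Also, the set $\{g\in A: gz_a\subset z_{a+1}\}$ lies in no proper free factor of $A$.

If $\rank A=1$ then $2^{L-1}\le|z_L|_A\le CK$ by Lemma~\ref{LemmaEnds}, and we are done.

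Assume that $\rank A\ge2$, and put $a=\lceil L/2\rceil$. By Lemma~\ref{LemmaForce} and induction, $z_a$ forces an edge of every splitting within distance $a-1$ of $T^A$ in $\FS(A)$. The segment $z_L$ contains $N=2^{L-a}$ nonoverlapping translates $h_1z_a,\dots,h_Nz_a$, with $h_i\in A$. We apply Lemma~\ref{LemmaEnds} to $z_L$.

\smallskip\textbf{Case \eqref{ItemInside}: $z_L$ lies in a fundamental domain for $g\in A$.} Let $d=d_{\FS(A)}(T^A,T^A_\phi)$. Then $d\le K$ if $A\ne F$, and $d=\Delta$ if $A=F$.

Suppose $d\le a-1$. Then $z_a$ forces an edge $e$ of $T_\phi^A$, and all the edges $h_ie$ lie on the axis of $g$ in $T^A_\phi$. The segments $h_iz_a$ lie in one fundamental domain for $g$, so the $h_i$ lie in distinct cosets $\langle g\rangle h_i$. The edges $h_ie$ are therefore in distinct $\langle g\rangle$-orbits, and $N\le2$. Whether or not $d\le a-1$, we get $L\le C(1+d)$.

\smallskip\textbf{Case \eqref{ItemOutside}: $z_L\subset[p,p']$.} Here $A\ne F$, and there is a path of length $d\le CK$ in $\PFS(A)$ from $(T^A,p)$ to $(T^A,p')$. If $d\le a-1$ then Lemma~\ref{LemmaCopies} applies to the segments $h_iz_a$ and gives $N\le2d+1$. Again $L\le C(1+d)$ in either event.
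\end{proof}

\begin{proof}[Proof of the Tower Theorem]
Choose an integer $L_0\le CK$ larger than the bound of Lemma~\ref{LemmaConstant} for proper free factors. We claim that
$$j-i\ge L_0^s\quad\Longrightarrow\quad\rank A(i,j)\ge\min(s+1,n).$$
This is clear for $s=0$. For the inductive step, divide $[i,j]$ into $L_0$ intervals of length at least $L_0^{s-1}$. If the claim fails then $A(i,j)$ is a proper free factor of rank at most $s$. By induction it has the same rank as the factor associated to each subinterval, and so it equals each of them. This contradicts the choice of $L_0$.

If $B$ has rank $k<n$, the claim gives $m<L_0^k$. If $B=F$, it shows that $A(i,j)=F$ whenever $j-i\ge L_0^{n-1}$. Lemma~\ref{LemmaConstant} then gives $\lfloor m/L_0^{n-1}\rfloor\le C(1+\Delta)$.
\end{proof}

\section{Proof of the Pushing Theorem}
\label{SectionPushing}

In this section constants may also depend on a bound $E$ for the number of edges of the graphs involved. This bound increases at each step of an induction whose depth depends only on $n$.

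\subsection{Graphs with legs}

A \emph{graph with legs} is a finite connected graph with a labelled set of valence one vertices, called \emph{tips}. The edges at the tips are the \emph{legs}, and the rest of the graph is the \emph{body}. An \emph{equivalence} is a homotopy equivalence that respects the tips, taken up to homotopy rel tips. A \emph{move} is an equivalence which collapses a forest disjoint from the tips, in some subdivision, or the inverse of such a collapse. The \emph{cost} of an equivalence is the least number of moves needed to express it.

Cost is subadditive, is unchanged by inversion, and does not increase when a leg is deleted. We need two further properties.
\begin{description}
\item[Gluing.] Let $H$ be a connected subgraph of the body of $G$. Regard the germs of the edges and legs of $G$ that leave $H$ as legs of $H$. Then any equivalence defined on $H$ extends to an equivalence defined on $G$, at no greater cost. Indeed, reattach the rest of $G$ to the tips after each move.
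\item[Word length.] If a self-equivalence of the rose $R$ has cost $c$, then the outer automorphism it represents has length at most $C(1+c)$. Indeed, a move changes the core of a marked graph to an equal or adjacent vertex of the spine of outer space, on which $\Out(F)$ acts properly and cocompactly \cite{CV}.
\end{description}

Let $\gamma$ be a path in the body that starts at the base of a leg. \emph{Pushing} the leg along $\gamma$ is the equivalence onto the graph in which that leg is attached at the other end of $\gamma$. It is the identity on the body and on the other legs, and it takes the old leg to $\gamma$ followed by the new leg. Pushing along one edge costs at most $4$.

Let $P_k(E)$ be $4$ plus the supremum of the costs of pushes along admissible paths. The supremum is over graphs with at most $E$ edges, legs included, whose body is immersed in $R$ and represents a free factor of rank at most $k$, possibly trivial. We shall prove that
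\begin{equation}\label{EqPush}
P_k(E)\le C\,\omega^k\,q_{n-1}^{\,k-1}\qquad(1\le k\le n-1).
\end{equation}

\subsection{Folding with logarithmically many slides}

Let $S$ be a finite graph immersed in $R$, and give its edges length one. A \emph{graph over $S$} is a graph with legs together with a $\pi_1$-injective map from its body to $S$. We require that the map take vertices to vertices, and take each edge to a vertex or to an immersed path, called the \emph{label} of the edge. The length of an edge is the length of its label.

Such a graph is \emph{two-gated} if, after the edges of length zero are collapsed, each vertex of the body has two directions with distinct images in $S$. Folding preserves this property. After that collapse, the body of a two-gated graph has no vertex of valence one.

Suppose that $e$ is an oriented edge, and that $\gamma$ is a path in a subgraph $H$ not containing $e$ which starts at the initial vertex of $e$. Suppose also that the label of $\gamma$ is an initial subpath of the label of $e$. To \emph{slide} $e$ along $\gamma$ is to push its initial germ along $\gamma$ and delete that subpath from its label. This is a fold, except that an edge which is used up is retained with length zero. By the Gluing property, a slide costs no more than the corresponding push in $H$.

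\begin{proposition}\label{PropFold}
Let $G$ be a graph over $S$ with at most $E$ edges and total length $V\ge1$. Suppose that its labels are admissible and that it represents a free factor of $F$ of rank $k$. Then the Stallings folding of $G$ to an immersed graph costs at most $C(1+\log V)P_k(E')$, where $E'$ depends only on $E$ and $n$. If $G$ is two-gated, it costs at most $C(1+\log V)P_{k-1}(E')$.
\end{proposition}

\begin{proof}
We describe a recursive procedure which makes a subgraph $H$ of the body immersed. The subgraph may be disconnected, and the rest of the graph is carried along. The \emph{core} of $H$ is what remains after deleting its contractible components and hanging trees. The recursion is on
$$2\,b_1(H)-\#\{\text{noncontractible components of }H\},$$
which is at most $2n$ and decreases when an edge of the core is removed. Edges of length zero are collapsed as they appear.

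\smallskip\textbf{The procedure.} As long as the core $D$ of $H$ is not immersed, perform the following \emph{round}.
\begin{enumerate}
\item Choose a longest edge $e$ of $D$, and apply the procedure to $D-e$.
\item Slide each end of $e$ as far as possible along the resulting immersed graph.
\item If $e$ survives, and its two ends now lie at the same vertex and begin with a common subpath, fold them together as far as possible.
\end{enumerate}
When the core is immersed, add the remaining edges of $H$ one at a time, working outward from the core and from one vertex in each contractible component. Slide each edge as far as possible along the part that is already immersed.

Between rounds, the vertices of $H$ are taken to be its branch points and the images of the vertices it had when the procedure was called. The latter include all points at which the rest of the graph is attached. The number of edges is therefore bounded in terms of the number at the time of the call. Each edge is crossed entirely by one of the edges present at that time, so its label is admissible. Since the depth of the recursion is bounded, all graphs that occur have boundedly many edges.

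If $e$ survives a round then the image of $D$ is immersed, and this round is the last one of the call. Otherwise the image of $D$ has volume at most
$$\operatorname{vol}(D)-|e|\le(1-1/C)\operatorname{vol}(D).$$
We call such a round \emph{shrinking}.

\smallskip\textbf{Counting the slides.} Let $\widehat G$ be the mod~$2$ homology cover of the body. All our operations are homotopy equivalences, so they identify the groups $H_1(\widehat G;\Z/2)$ at different stages. The \emph{support} of a subspace $\Lambda$ of this group is the union of the edges occurring in its cycles. Put
$$\Psi=\sum_{\Lambda\ne0}\log\,(\text{length of the support of }\Lambda).$$
Then $0\le\Psi\le C(1+\log V)$. Under a fold, the new support of $\Lambda$ lies in the image of the old one. So no term of $\Psi$ ever increases.

Consider a core $D$ as above, with preimage $\widehat D$. Every edge of $D$ lies on an embedded circle or a barbell. The square of that loop lifts to a closed loop in $\widehat D$ which crosses some lift of the edge exactly once. Using deck transformations, we see that $\widehat D$ is the support of $H_1(\widehat D;\Z/2)$. Hence each shrinking round decreases the corresponding term of $\Psi$ by a definite amount.

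Rounds at the same depth of the recursion do not overlap in time. So there are at most $C(1+\log V)$ shrinking rounds in all. Each call has at most one other round, and each round makes one call. By induction on the depth, there are at most $C(1+\log V)$ calls and rounds. Each of them directly performs boundedly many slides and boundedly many other moves.

Every slide is along an admissible path in an immersed subgraph with boundedly many edges, which proves the first estimate. The components of $D-e$ have rank less than $k$. So the only slides that can take place along a subgraph of rank $k$ are those of the hanging trees at the end of the outermost call. If $G$ is two-gated there are no such trees.
\end{proof}

\subsection{Pushing along a simple path}

\begin{proposition}\label{PropSimple}
Let $S$ be a graph with legs, with at most $E$ edges, whose body is the core graph of a free factor $B$ of rank $k$, where $2\le k\le n-1$. Pushing a leg along an admissible $B$-simple path $z$ costs at most $C\,q_{n-1}P_{k-1}(E')$, where $E'$ depends only on $E$ and $n$.
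\end{proposition}

\begin{proof}
Subdivide $S$ at the endpoints of $z$ and give its edges length one. Then $z$ has length at most $CQ_{n-1}$.

Choose a proper free factor $B'<B$ whose core graph carries $z$. Attach loops to that core graph to obtain a two-gated graph $G$ over $S$ for which $G\to S$ is a homotopy equivalence. Let $H\subset G$ be the image of the lift of $z$. It is connected and immersed, it has rank less than $k$, and it has boundedly many edges, each labelled by a subpath of $z$ or $\bar z$.

We have no control over the edges of $G$ outside $H$. The following claim replaces them with better ones.

\begin{description}
\item[Claim.] Let $G$ be two-gated and homotopy equivalent to the body of $S$. Let $H\subset G$ be a connected immersed subgraph with boundedly many edges, each labelled by a subpath of $z$ or $\bar z$. Choose boundedly many points of $H$ lying over vertices of $S$, and let $S^+$ be $S$ with new legs at their images. Then there is a graph with legs $G'\supset H$, with boundedly many edges and with the new legs at the chosen points, and an equivalence $G'\to S^+$ that extends $H\to S$ and costs at most $Cq_{n-1}P_{k-1}(E')$.
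\end{description}

We prove the claim by downward induction on the rank of $H$. Collapse any edge of length zero that has an endpoint outside $H$. Suppose that there is then no edge of length zero and that $G$ is not immersed. Two directions at some vertex have the same image, and at least one of them belongs to an edge outside $H$. Subdividing if necessary, slide that edge a unit distance along the other direction. This decreases the total length outside $H$, leaves $H$ unchanged, and keeps $G$ two-gated. These operations serve only to choose $G'$, so their cost is irrelevant. After finitely many of them we reach one of two situations.

\smallskip\textbf{Case 1: $G$ is immersed.} Then $G$ is isomorphic to the body of $S$, and we take $G'=S^+$. When $H$ has rank $k$ this is the only case.

\smallskip\textbf{Case 2: There is an edge $e$ of length zero with both endpoints in $H$.} Fold $H\cup e$ to an immersed graph $H_1$, whose rank is one more than that of $H$. This changes $G$ to a two-gated graph containing $H_1$. By induction we obtain $G_1'\supset H_1$, with new legs at the images of the chosen points.

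The map $H\cup e\to H_1$ is onto. So we may form $G'$ from $G_1'$ by replacing $H_1$ with $H\cup e$. We attach the new legs at the chosen points, and we attach each other edge or leg that met $H_1$ at a preimage of its attaching point.

By the Gluing property, the cost of $G'\to G_1'$ is at most the cost of folding $H\cup e$, regarded as a graph with boundedly many legs. If $H\cup e$ has rank less than $k$, the first estimate of Proposition~\ref{PropFold} bounds this cost by $Cq_{n-1}P_{k-1}(E')$. If it has rank $k$, the rest of $G$ consists of hanging trees. They have length zero because $G$ is two-gated. So $H\cup e$ is two-gated, and the second estimate gives the same bound. This proves the claim.

\smallskip
Now apply the claim to the original $H$, choosing the two endpoints of the lift of $z$. Delete the leg of $S$ that is to be pushed, and delete one or the other of the two new legs. We obtain equivalences $f_0$ and $f_1$ onto $S$ with the leg at the initial and terminal point of $z$, respectively. They agree on the body and on all other legs, and each costs at most $Cq_{n-1}P_{k-1}(E')$.

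Let $\pi$ be the push along the lift of $z$ in $G'$. That lift lies in $H$, so $\pi$ costs at most $P_{k-1}(E')$ by the Gluing property. The push along $z$ in $S$ is $f_1\circ\pi\circ f_0^{-1}$.
\end{proof}

\begin{proof}[Proof of the Pushing Theorem]
We first prove \eqref{EqPush}. An admissible path in an immersed graph consists of a subpath in the core and boundedly many edges outside it. By the Gluing property we may regard the hanging trees as legs and assume that the path lies in the core.

In rank one the path goes around at most $\omega$ times, so $P_1(E)\le C\omega$. In rank $k\ge2$ it is a concatenation of at most $\omega$ simple paths. Proposition~\ref{PropSimple} then gives
$$P_k(E)\le C\,\omega\,q_{n-1}\,P_{k-1}(E'),$$
and \eqref{EqPush} follows by induction.

Choose $\Phi$ as in Lemma~\ref{LemmaShortest}. The rose with petals labelled $\Phi(x_1),\dots,\Phi(x_n)$ is a two-gated graph over $R$. After subdividing each petal into at most three edges, all its labels are admissible. Its total length $V$ satisfies $1+\log V\le C\lambda$. Its Stallings folding is an equivalence onto $R$ that represents $\phi$. By Proposition~\ref{PropFold} and \eqref{EqPush}, this equivalence costs at most $C\lambda\,\omega^{n-1}q_{n-1}^{\,n-2}$.
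\end{proof}

\subsection{Proof of Theorem C}

The representative in Lemma~\ref{LemmaShortest} is found by conjugating by one letter at a time, since total displacement is a convex function on $T$. The procedure of Proposition~\ref{PropFold} is already an algorithm. The only steps of the proof that are not explicit are the cutting of a path into simple pieces, and the choices made in Proposition~\ref{PropSimple}.

The construction of $G'$ in that proposition uses only the following data, which we call a \emph{certificate} for $z$:
\begin{itemize}
\item a graph $H$ of rank less than $k$, immersed in $S$, with boundedly many edges, which is the image of a lift of $z$;
\item the pairs of points joined by the successive edges $e$ of length zero.
\end{itemize}
These data are subject to three conditions. Each identification, followed by folding, must raise the rank by one. The last folded graph must embed in $S$. If the last graph $H\cup e$ has rank $k$, it must be two-gated.

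Every simple path has a certificate, and any certificate yields the cost bound of Proposition~\ref{PropSimple}. A certificate is specified by one of finitely many combinatorial types together with boundedly many positions in $z$ and in $S$. The conditions can be checked by folding. So one can search for a certificate in polynomial time.

To push along a path, test all its subpaths for certificates and choose a decomposition into the least number of certified subpaths. There are at most $\omega$ of them.

The resulting sequence has at most $C(\lambda\omega)^{n-1}$ moves. This number is polynomial in the input length, because $\omega$ is at most the length of the longest admissible segment. Each move is found in polynomial time. After choosing maximal trees, each move represents one of finitely many outer automorphisms, which we write in the generators once and for all. By the lower bound in Theorem~B, the output has length at most $C(1+|\phi|)^{2n-2}$. \qed

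\end{document}
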